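\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,times}
\newcommand{\T}{{\mathrm{\scriptscriptstyle T}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}_n}
\newcommand{\pr}{\mathrm{pr}}
\renewcommand{\hat}{\widehat}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{condition}{Condition}
\theoremstyle{definition}
\newtheorem{remark}{Comment}[section]

\title[Efficiency of Kiefer--Wolfowitz estimators]{Efficiency of the Heckman--Singer Estimator and Other Kiefer--Wolfowitz Estimators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the limit distribution of the Heckman--Singer nonparametric maximum likelihood estimator of the finite-dimensional parameter in the mixed proportional hazards model. Suppose that the model is identified, the efficient information is non-singular, and the heterogeneity distribution has a non-zero absolutely continuous part. Then the estimator is root-$n$ consistent, asymptotically normal and efficient, and the likelihood ratio statistic is asymptotically chi-squared. Censoring, time-varying covariates and piecewise constant baseline hazards are allowed. No smoothness of the design is needed if the heterogeneity is confined to a bounded interval, and slightly more than one derivative suffices if it is unrestricted. The model typically has no least favourable direction, so the proof applies Neyman's orthogonalization along approximate directions whose size grows like a power of $n$. We extend the argument to general mixtures and apply it to the Kiefer--Wolfowitz estimator in the Neyman--Scott problem.
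\end{abstract}

\maketitle

\section{Introduction}

Consider $n$ independent spells whose durations $t_i$ follow the mixed proportional hazards model
\begin{equation}\label{model}
\pr\{t_i>t\mid x_i(\cdot),v_i\}=\exp\{-v_i\Lambda_{i,\theta_0}(t)\},\qquad
\Lambda_{i,\theta}(t)=\int_0^t\exp\{\theta^\T x_i(u)\}\,du .
\end{equation}
The target is $\theta_0\in\RR^k$. The covariate path $x_i(\cdot)$ may include known functions of time, such as interval indicators, so $\theta_0$ describes the baseline hazard as well as the covariate effects. The heterogeneity $v_i\ge0$ is unobserved and has an unknown distribution $G_0$. Each spell is censored at a time $\tau_i$, and we record $y_i=\min(t_i,\tau_i)$ and $d_i=1(t_i<\tau_i)$.

Heckman and Singer \cite{HS}, following Kiefer and Wolfowitz \cite{KW}, proposed to maximize
\begin{equation}\label{lik}
L_n(\theta,G)=\sum_{i=1}^n\log\int[v\exp\{\theta^\T x_i(y_i)\}]^{d_i}\exp\{-v\Lambda_{i,\theta}(y_i)\}\,dG(v)
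\end{equation}
over $\theta$ and over all distributions $G$. The resulting estimator $\hat\theta$ has become a standard tool of duration analysis. The papers \cite{KW,HS} prove consistency. To our knowledge the limit distribution of $\hat\theta$, and even its root-$n$ consistency, has remained open, and inference has rested on simulation evidence \cite{BM,GRZ}. The efficiency bound was computed in \cite{Hahn}, and conditions for its finiteness were given in \cite{RW}. Root-$n$ theory is available for other estimators, built from kernel smoothers \cite{BCR} or ranks \cite{HW}.

A tempting argument treats the number of support points of the maximizer $\hat G$ as fixed and invokes parametric theory. It is not valid for continuous $G_0$, because that number then diverges. The semiparametric argument \cite{MV} instead asks for a submodel through $(\hat\theta,\hat G)$ whose score is close to the efficient score. In the closest earlier work, van der Vaart \cite{vdV} proved efficiency in this way for a paired exponential model, the errors-in-variables model and symmetric scale mixtures, where it is enough to shift or rescale $\hat G$; see also \cite{MV2}. In model \eqref{model} there are two obstacles. First, $\hat G$ is discrete \cite{Lindsay}, so most perturbations of it are not probability measures. Second, the required perturbation usually does not exist even at $G_0$. It would have to invert a Laplace transform at a function with kinks or jumps.

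To get around both obstacles we use the orthogonalization of Neyman \cite{Neyman} in the form developed by Belloni, Chernozhukov and Kato \cite{BCK}. They protect a target coefficient from a non-regular nuisance estimator by means of an auxiliary regression. That regression need only be solved approximately, since its error is multiplied by the error in the nuisance parameter. Our auxiliary regression is that of the ordinary score $\zeta$ for $\theta$ on the scores for $G$:
\begin{equation}\label{aux}
\zeta=A\varphi_n+\psi+r_n,\qquad A\varphi=E\{\varphi(v)\mid y,d,x(\cdot)\},\qquad \int\varphi_n\,dG_0=0 .
\end{equation}
Here $r_n$ is an approximation error, and the efficient score $\psi$ satisfies
\begin{equation}\label{orth}
E_{\theta_0,G}(\psi)=0\quad\text{for every }G .
\end{equation}
We use \eqref{aux} only in the proof. The estimator itself is unchanged.

The argument has three steps. Step (i) shows that the fitted density converges at the rate $n^{-1/2}$ up to logarithms, so that $r_n$ need only be logarithmically small. Step (ii) reaches this accuracy by matching about $\log n/\log\log n$ moments, which makes $\varphi_n$ as large as a power of $n$. Step (iii) mixes a small multiple of $G_0$ into $\hat G$, which leaves room to move in the direction $\varphi_n\,dG_0$. By concavity this costs only a vanishing amount of log-likelihood. For rough designs the product of the errors in Steps (i) and (ii) just fails to be negligible. There we use a fourth observation: only a small fraction of the matched moments can contribute to the bias.

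Several ingredients are borrowed. The two-sided comparison of profile likelihoods is from \cite{MV}. Moving an estimator towards the truth in order to perturb it appears in \cite{WSe,Shen,vdG}, where the perturbing direction is fixed. Directions that change with $n$ are used in sieve theory \cite{CL}, and nearly parametric rates for analytic mixtures go back to \cite{GV}. The papers \cite{LT,vdG} treat functionals of mixtures that have no structural parameter.

The first main result is that
\begin{equation}\label{res1}
n^{1/2}(\hat\theta-\theta_0)=J^{-1}n^{-1/2}\sum_{i=1}^n\psi(w_i)+o_P(1)\to N(0,J^{-1})
\end{equation}
in distribution, where $w_i$ is the $i$th observation and $J=E(\psi\psi^\T)$ is the efficient information. Moreover, the profile log-likelihood $L_n(\theta)=\sup_GL_n(\theta,G)$ obeys
\begin{equation}\label{res2}
2\{L_n(\hat\theta)-L_n(\theta_0)\}\to\chi^2_k
\end{equation}
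in distribution. The second main result proves \eqref{res1} and \eqref{res2} for general mixture models. It applies in particular to the problem of Neyman and Scott \cite{NS}, which motivated \cite{KW}.

Throughout, $|\cdot|$ is the Euclidean norm and $\|\cdot\|_\infty$ the supremum norm. We write $\|\cdot\|_{P,j}$ for the $L^j$ norm under the true law $P$, $\|\cdot\|_1$ for the $L^1$ norm under the dominating measure, and $H^2(p,p')=\int(p^{1/2}-p'^{1/2})^2$. A dot denotes differentiation in $\theta$. The positive constants $c$ and $C$ may change between appearances. The notation $a\preceq b$ means $a\le n^{o(1)}b$, where the factor is non-random and uniform in all other arguments. The true law does not depend on $n$, and probabilities are outer probabilities where necessary.

\section{The Estimator, Conditions, and Results}

\subsection{The estimator and the orthogonal score}
Let $\mathcal G$ be the set of all distributions on an interval $\mathcal V$. We take the supremum defining $L_n(\theta)$ over $\mathcal G$, and let $\hat\theta\in\Theta$ be any estimator with $L_n(\hat\theta)\ge\sup_\Theta L_n-o_P(1)$. Since neither \eqref{lik} nor the score below uses the censoring time of a completed spell, we may regard $w=\{x(\cdot),\tau,y,d\}$ as observed. Its density $p_{\theta,G}$ is the integral in \eqref{lik}, and $p_0=p_{\theta_0,G_0}$.

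It is convenient to measure time by $s=\Lambda_{\theta_0}(t)$. Put
\[
S=\Lambda_{\theta_0}(y),\quad R=\Lambda_{\theta_0}(\tau),\quad \pi(s)=\pr(R>s),\quad
\xi(s)=x\{\Lambda_{\theta_0}^{-1}(s)\},\quad \Xi(s)=\int_0^s\xi ,
\]
and let $\bar s$ be the essential supremum of $R$. Let $\bar\xi(s)$ and $\bar\Xi(s)$ be the means of $\xi(s)$ and $\Xi(s)$ given $R>s$. Define
\[
f_G(s)=\int ve^{-vs}dG(v),\quad f_0=f_{G_0},\quad \bar F_0(s)=\int e^{-vs}dG_0(v),\quad \lambda_0=f_0/\bar F_0 ,
\]
and set $a=\xi+\Xi\lambda_0'/\lambda_0$ and $\bar a=\bar\xi+\bar\Xi\lambda_0'/\lambda_0$. With $\mathcal M(b)=d\,b(S)-\int_0^Sb\lambda_0$, differentiation gives $\zeta=\dot p_0/p_0=\mathcal M(a)$. The orthogonal score and its variance are
\begin{equation}\label{psi}
\psi=\mathcal M(a-\bar a),\qquad J=E\int_0^R(a-\bar a)(a-\bar a)^\T f_0\,ds .
\end{equation}
Property \eqref{orth} holds because
\[
E_{\theta_0,G}(\psi)=\int_0^{\bar s}E[\{a(s)-\bar a(s)\}1(R>s)]\Big\{f_G(s)-\lambda_0(s)\int e^{-vs}dG(v)\Big\}ds
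\]
and the first factor vanishes.

\subsection{Regularity conditions}
Let $c_1$ and $C_1$ be positive constants.

\begin{condition}\label{c1}
(i) The spells are independent and identically distributed, $v$ is independent of $\{x(\cdot),\tau\}$, \eqref{model} also holds conditionally on $\tau$, and $\theta_0$ is interior to the compact convex set $\Theta$;
(ii) $0<\tau\le C_1$, $E(\tau^{-c_1})<\infty$, and the supremum norm and total variation of $x(\cdot)$ on $[0,\tau]$ are at most $C_1$;
(iii) $G_0\in\mathcal G$ has a finite fourth moment and is not singular with respect to Lebesgue measure;
(iv) $J$ is non-singular, and $p_{\theta,G}=p_0$ almost everywhere implies $\theta=\theta_0$;
(v) either (a) $\mathcal V=[0,\infty)$ and $\bar\xi,\bar\Xi$ belong to the Sobolev space $W^{\alpha,2}(0,\bar s)$ for some $\alpha>1$, or (b) $\mathcal V=[0,\bar v]$ for some $\bar v<\infty$.
\end{condition}

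Parts (i) and (ii) describe a study with bounded follow-up and exogenous covariates. Part (iii) allows the gamma, log-normal, inverse Gaussian and uniform laws, and their mixtures with atoms, including an atom at zero. It requires no smoothness of $G_0$. Part (iv) asks for identification and a finite efficiency bound.

Part (v)(a) covers the unrestricted estimator. Its smoothness requirement does not involve $G_0$, and it holds if $\bar\xi$ and $\bar\Xi$ are continuous and piecewise twice continuously differentiable. Part (v)(b) bounds the range of the heterogeneity and in return asks nothing more of the design. Purely discrete covariates and atoms in the censoring distribution are then allowed, and the support of $G_0$ may be much smaller than $[0,\bar v]$.

\begin{remark}
Consider the usual specification in which $x(t)$ consists of a bounded time-invariant vector $z$, with coefficient $\beta$, and the indicators of all but the first interval in a partition of $[0,\bar\tau]$. Suppose that $\tau\le\bar\tau$, $\pr(\tau=\bar\tau\mid z)>0$, $\mathrm{var}(z)$ is non-singular and $\beta_0\ne0$. Then part (iv) holds.

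Indeed, if $p_{\theta,G}=p_0$, the survival functions on the first interval show that $G$ is $G_0$ rescaled by $\exp\{(\beta_0-\beta)^\T z\}$ for almost every $z$. Hence $\beta=\beta_0$, $G=G_0$ and $\theta=\theta_0$. Next, if $e^\T Je=0$, then \eqref{psi} and $a\lambda_0=(\Xi\lambda_0)'$ show that $e^\T\xi(s)$ agrees with a non-random function for almost every $s<R$. Taking $s$ small shows that $e$ gives no weight to $z$. So $e^\T\xi$ is a step function starting at zero, whose first jump, if any, is at a multiple of the non-constant variable $\exp(\beta_0^\T z)$. Therefore $e=0$.

If also $\tau=\bar\tau$ and, for example, $z$ is uniform on a polytope, then $\pi$, $\pi\bar\xi$ and $\pi\bar\Xi$ are continuous and piecewise analytic on $[0,\bar s]$. So are the bounded ratios $\bar\xi$ and $\bar\Xi$, and the smoothness in (v)(a) holds.
\end{remark}

\subsection{Results}
The next theorem rests on the general theory of Section 3 and is proved in Appendix B. Write $Z_n=n^{-1/2}\sum_i\psi(w_i)$ and $Q_n(h)=h^\T Z_n-h^\T Jh/2$.

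\begin{theorem}\label{t1}
Under Condition \ref{c1}, $\psi$ is the efficient score, \eqref{res1} and \eqref{res2} hold, and for every $M<\infty$,
\begin{equation}\label{res3}
\sup_{|h|\le M}|L_n(\theta_0+n^{-1/2}h)-L_n(\theta_0)-Q_n(h)|=o_P(1).
\end{equation}
\end{theorem}

Thus $\hat\theta$ is asymptotically linear with the efficient influence function, and so it is regular and efficient. Inference can be based on the profile likelihood alone.

\begin{corollary}\label{cor1}
Under Condition \ref{c1}, for each coordinate $j$, the statistic $2\{L_n(\hat\theta)-\sup_{\theta:\theta_j=\theta_{0j}}L_n(\theta)\}$ converges in distribution to $\chi_1^2$. For each $h\in\RR^k$,
\[
2L_n(\hat\theta)-L_n(\hat\theta+n^{-1/2}h)-L_n(\hat\theta-n^{-1/2}h)=h^\T Jh+o_P(1).
\]
\end{corollary}

The first statement yields confidence intervals and the second yields standard errors. Neither requires a bandwidth or a choice of the number of support points.

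\begin{remark}
Theorem \ref{t1} does not cover singular $G_0$, and Section 4 shows that some restriction of this kind is needed for Kiefer--Wolfowitz estimators. It also does not cover an unbounded range $\mathcal V$ combined with a rough design. The Weibull hazard, $x(t)=\log t$, is excluded by part (ii); with time-invariant covariates its information is singular \cite{Hahn}.
\end{remark}

\section{Inference on the structural parameter in general mixture problems}

Now let $w_1,\ldots,w_n$ be a sample from $p_0=p_{\theta_0,G_0}$, where
\[
p_{\theta,G}(w)=\int p_\theta(w\mid v)\,dG(v)
\]
for a given family of densities $p_\theta(\cdot\mid v)$. Here $G$ ranges over all distributions on a measurable space $\mathcal V$, and $\theta_0$ is interior to a compact convex set $\Theta\subset\RR^k$. Define $L_n$ and $\hat\theta$ as before. Let $\zeta=\dot p_0/p_0$ and $A\varphi=p_{\theta_0,\varphi G_0}/p_0$, where $\varphi G_0$ is the signed measure with density $\varphi$. The nuisance tangent space is the closure in $L^2(P)$ of the functions $A\varphi$ with $\varphi$ bounded and $\int\varphi\,dG_0=0$. The efficient score $\psi$ is the residual from projecting $\zeta$ on this space, and $J=E(\psi\psi^\T)$.

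Below, $\ell_n=(\log n)^{C_1}$ with $C_1\ge1$, and the conditions need only hold for large $n$.

\begin{condition}\label{c2}
(i) The map $\theta\mapsto p=p_\theta(w\mid v)$ is twice continuously differentiable, and $\int(|\dot p|^4/p^3+|\ddot p|)\le C_1$ for all $\theta$ and $v$;
(ii) $H(p_{\theta,G},p_0)\to0$ implies $\theta\to\theta_0$, and $\|\dot p_{\theta_0,G}-\dot p_0\|_1\le C_1H^{c_1}(p_{\theta_0,G},p_0)$ for all $G$;
(iii) there are sets $\W$ with $P(\W^c)=o(n^{-1})$ on which $p_0>0$ and, for all $\theta$ and $v$,
\[
p\le e^{\ell_n}p_0,\qquad |\dot p|+|\ddot p|\le\ell_n(p+n^{-2}p_0);
\]
(iv) for some $D_n\in[1,\ell_n]$ and each $\theta$ there is a linear space of bounded functions on $\W$, of dimension at most $D_n$, that approximates every $p_{\theta,G}/p_0$ uniformly on $\W$ to within $n^{-2}$.
\end{condition}

Condition \ref{c2} is suited to kernels that are analytic in a low-dimensional statistic. It does not require $\mathcal V$ to be compact or the likelihood ratios to be bounded. The next condition concerns the auxiliary regression \eqref{aux}.

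\begin{condition}\label{c3}
(i) The matrix $J$ is non-singular;
(ii) there are functions $\psi_n$ with $\|\psi_n\|_\infty\preceq1$ and $\int\psi_n\,p_{\theta_0}(\cdot\mid v)=0$ for all $v$;
(iii) there are $\gamma\in(0,1/2)$ and functions $\varphi_n$ with $\int\varphi_n\,dG_0=0$, $\|\varphi_n\|_\infty\preceq n^{1/2-\gamma}$ and $\sup_{\W}|A\varphi_n|\preceq1$;
(iv) the error $r_n=\zeta-A\varphi_n-\psi_n$ satisfies $\|r_n\|_{P,2}^2\,D_n\log\ell_n\to0$.
\end{condition}

Part (iv) is a product condition of the kind used in \cite{BCK}, because $D_n\log\ell_n/n$ is the squared Hellinger rate of the fitted density. Parts (iii) and (iv) together allow polynomial size in exchange for logarithmic accuracy. This is what a severely ill-posed operator $A$ can deliver.

\begin{theorem}\label{t2}
Under Conditions \ref{c2} and \ref{c3}, \eqref{res1}, \eqref{res2}, \eqref{res3} and the conclusions of Corollary \ref{cor1} hold.
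\end{theorem}

\section{The Neyman--Scott problem}

Let $w_i=(y_{i1},\ldots,y_{im})$ with $m\ge2$ fixed, where the $y_{ij}$ are independent $N(v_i,\theta_0)$ given $v_i\sim G_0$. Let $\mathcal V=\RR$, and let $\Theta\subset(0,\infty)$ be a compact interval with $\theta_0$ in its interior. Denote the within-group variance by $\widetilde\theta=\sum_{i,j}(y_{ij}-\bar y_i)^2/\{n(m-1)\}$.

\begin{corollary}\label{cor2}
(i) If $G_0$ is not singular and $\int e^{c|v|}dG_0(v)<\infty$ for some $c>0$, then $\hat\theta=\widetilde\theta+o_P(n^{-1/2})$. Hence $n^{1/2}(\hat\theta-\theta_0)\to N\{0,2\theta_0^2/(m-1)\}$ in distribution. Moreover, \eqref{res2} holds.
(ii) If $G_0$ is a point mass and $\hat\theta$ is an exact maximizer, then $\liminf_n\pr(\hat\theta\le\theta_0)>1/2$.
\end{corollary}

In case (ii) the estimator has no non-degenerate centred normal limit at any rate.

\appendix
\section{Proof of Theorem \ref{t2}}

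\subsection{Two probability inequalities}
Let $N_{[\,]}(u,\mathcal F)$ be the number of brackets of Hellinger size $u$ needed to cover a class $\mathcal F$ of densities. The first lemma is Theorem 1 of \cite{WS}.

\begin{lemma}\label{lws}
There are universal constants $\kappa_1,\ldots,\kappa_4>0$ with the following property. If
\[
\int_{\varepsilon^2/2^8}^{2^{1/2}\varepsilon}\{\log N_{[\,]}(u/\kappa_3,\mathcal F)\}^{1/2}du\le\kappa_4n^{1/2}\varepsilon^2,
\]
then, with probability at least $1-4\exp(-\kappa_2n\varepsilon^2)$, every $p\in\mathcal F$ with $H(p,p_0)\ge\varepsilon$ satisfies $\sum_i\log(p/p_0)(w_i)\le-\kappa_1n\varepsilon^2$.
\end{lemma}

\begin{lemma}\label{lb}
Let $\mathcal X_n$ be a class of functions with $\|\chi\|_\infty\le n^{-c}$ and $E(\chi^2)\le n^{-1-c}$. Suppose that it is covered by $\exp(n^{o(1)})$ balls of radius $n^{-3/2}$ in the supremum norm. Then $\sup_{\chi\in\mathcal X_n}|\sum_i\{\chi(w_i)-E\chi\}|=o_P(1)$.
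\end{lemma}

\begin{proof}
Choose one member of the class in each ball. Replacing $\chi$ by it changes the sum by at most $4n^{-1/2}$. By Bernstein's inequality, each of the chosen sums exceeds a fixed $\eta>0$ in absolute value with probability at most $2\exp(-c_\eta n^{c})$. A union bound completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
We subtract $\sum_i\log p_0(w_i)$ from $L_n$, so that $L_n(\theta_0)\ge0$. We work on the event that every $w_i$ lies in $\W$, whose probability tends to one. Steps 1--3 use Condition \ref{c3}(iv) only through $\|r_n\|_{P,2}\to0$. The identity $p-p_0=2p_0^{1/2}(p^{1/2}-p_0^{1/2})+(p^{1/2}-p_0^{1/2})^2$ gives
\begin{equation}\label{hel}
\Big|\int\chi(p-p_0)\Big|\le2H(p,p_0)\|\chi\|_{P,2}+H^2(p,p_0)\|\chi\|_\infty .
\end{equation}

\textit{Step} 1. We show that for all $\theta$, $\theta'$ and $G$,
\begin{equation}\label{lip}
H(p_{\theta,G},p_{\theta',G})\le C|\theta-\theta'|,\qquad|\theta-\theta_0|\le CH(p_{\theta,G},p_0).
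\end{equation}
The first bound holds for each kernel, since its Fisher information is bounded, and it passes to mixtures by convexity of $H^2$.

For the second, note that $\psi_n$ is orthogonal to the tangent space while $A\varphi_n$ belongs to it. Hence $\|\psi_n-\psi\|_{P,2}\le\|r_n\|_{P,2}\to0$. Since $E(\psi\zeta^\T)=J$, we can fix $j$ such that $E(\psi_j\zeta^\T)$ is non-singular. If $H(p_{\theta,G},p_0)\to0$, then $\theta\to\theta_0$ and $H(p_{\theta_0,G},p_0)\to0$. By orthogonality and Condition \ref{c2}(i)--(ii),
\[
\int\psi_j(p_{\theta,G}-p_0)=\int\psi_j(p_{\theta,G}-p_{\theta_0,G})=\{E(\psi_j\zeta^\T)+o(1)\}(\theta-\theta_0).
\]
The left side is at most $CH(p_{\theta,G},p_0)$ in norm. This proves the bound when the Hellinger distance is small, and otherwise it holds because $\Theta$ is bounded.

\textit{Step} 2. Let $\delta_n^2=C_2D_n\log\ell_n/n$ with $C_2$ large. We show that, with probability tending to one,
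\begin{equation}\label{rate}
\sup_{\theta,G}L_n(\theta,G)\le\ell_n^C,\qquad
L_n(\theta,G)\le-cnH^2(p_{\theta,G},p_0)\ \text{ whenever }H(p_{\theta,G},p_0)>\delta_n .
\end{equation}
Condition \ref{c2}(iii) implies that on $\W$, for every $G$ and $b\ge n^{-2}$,
\begin{equation}\label{gron}
\theta\mapsto\log(p_{\theta,G}+bp_0)\ \text{ is Lipschitz with constant }\ell_n .
\end{equation}
On $\W$ the ratios $p_{\theta,G}/p_0$ are bounded by $e^{\ell_n}$ and are Lipschitz in $\theta$ with constant $2\ell_ne^{\ell_n}$. By Condition \ref{c2}(iv) and a volume bound, they have a $Cn^{-2}$-net in the supremum norm on $\W$ with at most $\exp(\ell_n^C)$ members. We call it the basic net.

Put $\bar p=(p+p_0)/2$. By concavity, $\sum_i\log(p/p_0)(w_i)\le2\sum_i\log(\bar p/p_0)(w_i)$. The right side changes by $O(n^{-1})$ on moving to the basic net. At each net point it exceeds $2x$ with probability at most $e^{-x}$, by Markov's inequality. This gives the first part of \eqref{rate}.

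For the second part, collapse $\W^c$ to a single point. A density $p$ gives $\W^c$ mass at most $2H^2(p,p_0)+2P(\W^c)$. Hence collapsing changes $H(p,p_0)$ by a factor $1+o(1)$ whenever $H^2(p,p_0)\ge n^{-1}$. Fix $\delta\in[\delta_n,4]$ and $n^{-1}\le u\le C\delta$. We bracket the densities $\bar p_{\theta,G}$ with $H(p_{\theta,G},p_0)\le\delta$. At the collapsed point $C\delta/u$ brackets of size $u$ suffice.

On $\W$, by \eqref{lip}, we can move $\theta$ by at most $u/\ell_n$ to one of $(C\ell_n\delta/u)^k$ points. By \eqref{gron} this changes $\bar p_{\theta,G}$ by a factor between $e^{-u}$ and $e^u$, and the Hellinger distance stays below $C\delta$. So fix $\theta$, and consider the norm
\[
\|g\|_*=\inf\{\|g_1\|_{P,2}+\delta^{-1}\|g_2\|_{P,1}:g=g_1+g_2\}
\]
on functions on $\W$. The identity preceding \eqref{hel} shows that $g=p_{\theta,G}/p_0-1$ has $\|g\|_*\le C\delta$. Add the constants to the space in Condition \ref{c2}(iv), and take an Auerbach basis $(e_j)$ for it. This means that the $e_j$ and their coordinate functionals all have norm one. The approximant of $g$ has coordinates bounded by $C\delta$, which we round to multiples of $u^2/(D_n\delta)$.

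The result is at most $(CD_n\delta^2/u^2)^{D_n+1}$ brackets for $g$, of half-width
\[
\omega=n^{-2}+\frac{u^2}{D_n\delta}\sum_j|e_j|,\qquad\|\omega\|_*\le Cu^2/\delta .
\]
Since $\bar p\ge p_0/2$, the corresponding brackets for $\bar p$ have squared Hellinger size at most $CE\min(\omega^2,\omega)$. This is at most $Cu^2$, because $\min(\omega^2,\omega)\le4\omega_1^2+2|\omega_2|$ whenever $\omega=\omega_1+\omega_2$.

Altogether $\log N_{[\,]}(Cu)\le CD_n\log(\ell_n\delta/u)$, and the entropy integral is at most $C\delta(D_n\log\ell_n)^{1/2}$. Also $H(\bar p,p_0)\ge H(p,p_0)/4$. Lemma \ref{lws} therefore applies with $\varepsilon=c\delta$ to the shell $\delta/2<H(p_{\theta,G},p_0)\le\delta$. Summing over dyadic $\delta$ and using $n\delta_n^2\to\infty$ proves \eqref{rate}.

By \eqref{lip} and \eqref{rate}, every $\theta$ with $L_n(\theta)\ge-1$ lies in $\Theta_n=\{\theta:|\theta-\theta_0|\le C\delta_n\}$. In particular $\hat\theta\in\Theta_n$ with probability tending to one. For $\theta\in\Theta_n$, Condition \ref{c2}(iii) and \eqref{gron} give
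\[
|\log(p_{\theta,G_0}/p_0)-(\theta-\theta_0)^\T\zeta|\le C\ell_n^2\delta_n^2\quad\text{on }\W .
\]
Choose $\hat G_\theta$ with $L_n(\theta,\hat G_\theta)\ge L_n(\theta)-n^{-1}$. As $\sum_i\zeta(w_i)=O_P(n^{1/2})$, we conclude from \eqref{rate} that, with probability tending to one,
\begin{equation}\label{crude}
L_n(\theta,G_0)\ge-\ell_n^C,\qquad H(p_{\theta,\hat G_\theta},p_0)\le\ell_n^Cn^{-1/2}\qquad(\theta\in\Theta_n).
\end{equation}

\textit{Step} 3. For $\theta,\theta'\in\Theta_n$ write $h=n^{1/2}(\theta-\theta_0)$ and $h'=n^{1/2}(\theta'-\theta_0)$, and define the bias term
\[
b_n(\theta)=n^{1/2}\int_{\W}r_n(p_{\theta_0,\hat G_\theta}-p_0).
\]
We show that, uniformly in $\theta$ and $\theta'$,
\begin{equation}\label{key}
L_n(\theta')-L_n(\theta)\ge Q_n(h')-Q_n(h)-|h'-h|\,|b_n(\theta)|-o_P(1)(1+|h|+|h'|)^2 .
\end{equation}
Let $\epsilon=\exp\{-(\log n)^{1/2}\}$ and $\Delta=\theta'-\theta$. Define
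\[
G=(1-\epsilon)\hat G_\theta+\epsilon G_0,\qquad G'=G-\Delta^\T\varphi_nG_0,\qquad p=p_{\theta,G},\qquad p'=p_{\theta',G'} .
\]
Since $\|\Delta^\T\varphi_n\|_\infty\preceq n^{-\gamma}$, for large $n$ the measure $G'$ is a probability measure with $G'\ge\epsilon G_0/2$. Concavity in $G$, \eqref{rate} and \eqref{crude} give $L_n(\theta,G)\ge L_n(\theta)-n^{-1}-2\epsilon\ell_n^C$. Hence
\begin{equation}\label{sand}
L_n(\theta')-L_n(\theta)\ge\sum_{i=1}^n\log\{1+u(w_i)\}-o(1),\qquad u=(p'/p-1)1_{\W}.
\end{equation}

We first approximate $u$. By \eqref{lip}, \eqref{crude} and convexity, $H(p_{\vartheta,G},p_0)\preceq n^{-1/2}$ for all $\vartheta\in\Theta_n$. By \eqref{gron}, on $\W$ we have $\min(p,p')\ge\epsilon p_0/4$, $p_{\vartheta,G}\le2p$ and $p_{\vartheta,G_0}\le2p_0$. Taylor's theorem and Condition \ref{c2}(iii) now give, on $\W$,
\[
|p'-p-\Delta^\T(\dot p_{\theta_0,G}-p_0A\varphi_n)|\le C\ell_n\delta_n^2(p+\|\varphi_n\|_\infty p_0)\preceq n^{-1/2-\gamma}p .
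\]
In particular $\|u\|_\infty\preceq n^{-1/2}$. Put $\zeta_n=(\zeta-A\varphi_n)1_{\W}=(\psi_n+r_n)1_{\W}$. Then $\|\zeta_n\|_\infty\preceq1$ and $\zeta_n\to\psi$ in $L^2(P)$. The remainder $\rho=u-\Delta^\T\zeta_n$ satisfies, on $\W$,
\[
|p\rho-\Delta^\T\{\dot p_{\theta_0,G}-\dot p_0-\zeta_n(p-p_0)\}|\preceq n^{-1/2-\gamma}p .
\]
Condition \ref{c2}(ii) therefore yields $\int|\rho|p\preceq n^{-1/2-c}$. Since $p_0\le4p/\epsilon$ on $\W$, we obtain
\begin{equation}\label{rho}
\|\rho\|_\infty\preceq n^{-1/2},\qquad E(\rho^2)\preceq n^{-1-c}.
\end{equation}

Next we compute the mean of $u$, treating $p$ and $p'$ as fixed:
\[
E(u)=-\int_{\W^c}(p'-p)-\int\rho(p-p_0)-\Delta^\T\int\zeta_n(p-p_0).
\]
For $\vartheta\in\Theta_n$, both $p_{\vartheta,G}$ and $p_{\vartheta,G_0}$ give $\W^c$ mass $\preceq n^{-1}$. By H\"older's inequality and Condition \ref{c2}(i), the first term is thus $\preceq n^{-5/4}+n^{-1-\gamma}$ in absolute value. The second is $o(n^{-1})$ by \eqref{hel} and \eqref{rho}. We split the third at $p_{\theta_0,G}$. Condition \ref{c2}(i)--(ii) gives
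\[
\int\zeta_n(p_{\theta,G}-p_{\theta_0,G})=\{J+o(1)\}(\theta-\theta_0).
\]
The orthogonality of $\psi_n$ gives
\[
\int\zeta_n(p_{\theta_0,G}-p_0)=(1-\epsilon)n^{-1/2}b_n(\theta)-\int_{\W^c}\psi_n(p_{\theta_0,G}-p_0),
\]
where the last integral has norm $\preceq n^{-1}$. Finally, $E(u^2)=\Delta^\T\{J+o(1)\}\Delta+o(n^{-1})$ and $n\|u\|_\infty^3\to0$. Combining these facts,
\begin{equation}\label{mean}
nE\log(1+u)\ge\tfrac12(h^\T Jh-h'^\T Jh')-|h'-h|\,|b_n(\theta)|-o(1)(1+|h|+|h'|)^2 .
\end{equation}

It remains to control the fluctuations. Consider the functions $\chi=\log(1+u)-\Delta^\T\zeta_n$ as $\theta,\theta'$ range over $\Theta_n$ and $\hat G_\theta$ ranges over all distributions that obey the Hellinger bound in \eqref{crude}. This class is non-random. It satisfies the size conditions of Lemma \ref{lb} by \eqref{rho}. It satisfies the covering condition by the basic net and the bound $\min(p,p')\ge\epsilon p_0/4$. Moreover, $n^{-1/2}\sum_i\{\zeta_n(w_i)-E\zeta_n\}=Z_n+o_P(1)$. Together with \eqref{sand} and \eqref{mean}, this proves \eqref{key}.

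\textit{Step} 4. By \eqref{hel} and Condition \ref{c3}(iv), $b_n(\theta)=o(1)$ whenever $H(p_{\theta_0,\hat G_\theta},p_0)\le C\delta_n$. By \eqref{rate}, this Hellinger bound holds at $\theta_0$. Applying \eqref{key} from $\theta_0$ to $\theta$ then gives $\inf_{\Theta_n}L_n(\theta)\ge-Cn\delta_n^2$ with probability tending to one. By \eqref{lip} and \eqref{rate}, the Hellinger bound consequently holds throughout $\Theta_n$. Applying \eqref{key} in both directions, we obtain, uniformly on $\Theta_n$,
\begin{equation}\label{final}
L_n(\theta)-L_n(\theta_0)=Q_n(h)+o_P(1)(1+|h|)^2 .
\end{equation}

This contains \eqref{res3}. Since $J$ is positive definite, \eqref{final} shows that every $\theta$ with $L_n(\theta)\ge L_n(\theta_0)-1$ has $h=O_P(1)$. Comparing $\hat h=n^{1/2}(\hat\theta-\theta_0)$ with the maximizer $J^{-1}Z_n$ of $Q_n$ then gives $\hat h=J^{-1}Z_n+o_P(1)$, which is \eqref{res1}. The remaining statements follow by substituting in \eqref{final} and by maximizing $Q_n$ subject to $h_j=0$. \qed

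\section{Proofs for Section 2}

\subsection{Matching moments}

\begin{lemma}\label{lm}
(i) Let $B\subset\RR$ be bounded with Lebesgue measure $|B|>0$. Then for all $K\ge1$, every polynomial $U(v)=\sum_{j\le K}U_jv^j$ satisfies $\sum_j|U_j|\le C^K\int_B|U|$.
(ii) If $G_0$ is not singular, there is a bounded set $B$ with the following property. For all $K\ge1$ and $m_0,\ldots,m_K$ there is a function $\varphi$, vanishing outside $B$, such that $\int v^j\varphi\,dG_0=m_j$ for $j\le K$ and $\|\varphi\|_\infty\le C^K\max_j|m_j|$.
\end{lemma}

\begin{proof}
Part (i) is a form of Remez's inequality. We have $|U|\le2|B|^{-1}\int_B|U|$ on a subset of $B$ of measure at least $|B|/2$. That subset contains points $v_0,\ldots,v_K$ with $|v_i-v_j|\ge c|i-j|/K$. The absolute values of the coefficients of the $i$th Lagrange polynomial for these points sum to at most $C^KK^K/\{i!(K-i)!\}\le(2eC)^K$. Interpolation gives (i).

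For (ii), choose $B$ of positive measure on which $G_0$ dominates a multiple of Lebesgue measure. By (i), the functional $U\mapsto\sum_jU_jm_j$ has norm at most $C^K\max_j|m_j|$ on the polynomials of degree at most $K$ in $L^1(B,G_0)$. The Hahn--Banach theorem represents it by the required $\varphi$.
\end{proof}

\subsection{Verification of Condition \ref{c2}}
By Condition \ref{c1}(ii)--(iii), $cy\le\Lambda_\theta(y)\le Cy$ and $|\dot\Lambda_\theta|+|\ddot\Lambda_\theta|\le C\Lambda_\theta$. The functions $f_0$ and $\bar F_0$ are positive and three times continuously differentiable on $[0,\bar s]$. In particular $c\le p_0\le C$, and $\psi$ is bounded.

Parts (i) and (iii). Put $V=v\Lambda_\theta(y)$. The kernel satisfies $|\dot p|+|\ddot p|\le C(1+V)^2p$ and $p\le Cy^{-1}(1+V)e^{-V}$. Under $p$ the variable $V$ is a censored standard exponential, which gives (i). Take $\W=\{y\ge n^{-C_3}\}$. For large $C_3$ we have $P(\W^c)=o(n^{-1})$, because $E(\tau^{-c_1})<\infty$ and $p_0\le C$. Part (iii) follows by treating the cases $V\le C\log n$ and $V>C\log n$ separately.

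Part (iv). Write
\begin{equation}\label{repr}
p_{\theta,G}=\{e^{\theta^\T x(y)}/\Lambda_\theta(y)\}^dF_{d,G}\{\log\Lambda_\theta(y)\},\qquad
F_{d,G}(u)=\int(ve^u)^d\exp(-ve^u)\,dG(v).
\end{equation}
The functions $F_{d,G}$ are analytic and bounded by one on the strip $|\mathrm{Im}\,u|\le1$. On a unit interval, the Taylor polynomial of degree $j$ about the midpoint has error at most $2^{-j}$. On $\W$ the argument ranges over $O(\log n)$ unit intervals, and degree $O(\log n)$ is enough. So (iv) holds with $D_n=C(\log n)^2$.

Part (ii). Suppose that $H(p_{\theta_j,G_j},p_0)\to0$. Along a subsequence $\theta_j\to\theta$ and $G_j\to G$ vaguely. Then $p_{\theta_j,G_j}\to p_{\theta,G}$ pointwise, so $p_{\theta,G}=p_0$ almost everywhere. Integration shows that $G$ has mass one, and hence $\theta=\theta_0$.

For the second assertion put $F=F_{1,G}-F_{1,G_0}$ and $\varepsilon=\|p_{\theta_0,G}-p_0\|_1$. The completed spells give $\int|F(u)|\pi(e^u)du\le\varepsilon$. Also $\int|F''|\le C$, since $F_{1,G}$ is a mixture of translates of one smooth density. For $\eta>0$,
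\[
|F'(u)|\le\eta^{-1}\{|F(u)|+|F(u-\eta)|\}+\int_{u-\eta}^u|F''| .
\]
As $\pi$ is non-increasing, the choice $\eta=\varepsilon^{1/2}$ gives $\int|F'(u)|\pi(e^u)du\le C\varepsilon^{1/2}$. This integral also bounds $E|F(\log R)|$, because $F(-\infty)=0$. Differentiating \eqref{repr} and using $F_{0,G}'=-F_{1,G}$, we find
\[
\|\dot p_{\theta_0,G}-\dot p_0\|_1\le C\Big\{\varepsilon+\int|F'(u)|\pi(e^u)du+E|F(\log R)|\Big\}\le C\varepsilon^{1/2}\le CH^{1/2}(p_{\theta_0,G},p_0).
\]

\subsection{The auxiliary regression}
For a function $b$ on $[0,\bar s]$ define
\[
Tb=d\,\frac{b(S)}{f_0(S)}-\frac{1-d}{\bar F_0(S)}\int_0^Sb .
\]
Direct calculation gives $E(Tb)=0$, $p_{\theta_0,G}/p_0-1=T(f_G-f_0)$ and $A\varphi=Tf_{\varphi G_0}$ when $\int\varphi\,dG_0=0$. It also gives
\begin{equation}\label{q}
\zeta-\psi=\mathcal M(\bar a)=Tq,\qquad q(s)=f_0(s)\Big\{\bar a(s)-\int_0^s\bar a\lambda_0\Big\}.
\end{equation}
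An exact least favourable direction would thus require $q$ to be a Laplace transform. Since $E(\int_0^Rb)^2\le\bar s\int b^2\pi$, we have
\begin{equation}\label{norm}
c\int b^2\pi\le\|Tb\|_{P,2}^2\le C\int b^2\pi,\qquad\|Tb\|_\infty\le C\|b\|_\infty .
\end{equation}

Let $K_n=\lfloor\log n/\log\log n\rf\relax\rfloor$. Then $C^{K_n}=n^{o(1)}$, and $\lfloor\kappa K_n\rfloor!=n^{\kappa+o(1)}$ for fixed $\kappa>0$. Supremum norms of functions of $s$ are taken over $[0,\bar s]$, and vector-valued functions are treated one coordinate at a time.

\begin{lemma}\label{lr}
Let $U$ be a polynomial of degree at most $K\le K_n$. Then $\|U\|_\infty+\|U'\|_\infty\preceq\|TU\|_{P,2}$. Moreover, there is $\varphi$ with
\[
\int\varphi\,dG_0=0,\qquad\|\varphi\|_\infty\preceq K!\,\|TU\|_{P,2},\qquad\|f_{\varphi G_0}-U\|_\infty\le n^{-2}\|TU\|_{P,2}.
\]
\end{lemma}

\begin{proof}
By \eqref{norm} and Lemma \ref{lm}(i) with $B=[0,\bar s/2]$, $\sum_j|U_j|\preceq\|TU\|_{P,2}$. This gives the first claim. If $\varphi$ is bounded with bounded support and moments $m_j=\int v^j\varphi\,dG_0$, then $f_{\varphi G_0}(s)=\sum_jm_{j+1}(-s)^j/j!$. Use Lemma \ref{lm}(ii) to obtain $m_0=0$ and $m_{j+1}=(-1)^jj!\,U_j$ for $j\le4K_n$, where $U_j=0$ for $j>K$. The remaining terms of the series sum to at most $C^{K_n}\|\varphi\|_\infty/(4K_n)!\preceq n^{-3}\|TU\|_{P,2}$.
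\end{proof}

Fix $\gamma\in(0,1/4]$ and put $K_\pm=\lfloor(1/2\pm\gamma)K_n\rfloor$. Let $\mathcal E_\pm$ be the image under $T$ of the polynomials of degree at most $K_\pm$. Let $TU_n$ be the projection of $Tq$ on $\mathcal E_-$ in $L^2(P)$, and put $\sigma_n=\|T(q-U_n)\|_{P,2}$. Take $\psi_n=\psi$, and let $\varphi_n$ be the function that Lemma \ref{lr} associates with $U_n$.

Since $\|TU_n\|_{P,2}\le C$, Condition \ref{c3}(ii)--(iii) holds, and $r_n=T(q-U_n)+O(n^{-2})$ uniformly. We show below that $\sigma_n\to0$. This identifies \eqref{psi} as the efficient score, so Condition \ref{c3}(i) holds too.

\subsection{Proof of Theorem \ref{t1} and Corollary \ref{cor1}: case (a)}
We may assume that $\alpha\le2$. As $f_0$ and $\lambda_0'/\lambda_0$ are twice continuously differentiable, $q\in W^{\alpha,2}(0,\bar s)$. Such a function lies within $CK^{-\alpha}$ in $L^2(0,\bar s)$ of a polynomial of degree $K$ \cite{CQ}. By \eqref{norm},
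\[
\sigma_n^2D_n\log\ell_n\le C(\log n)^{2-2\alpha}(\log\log n)^{1+2\alpha}\to0 .
\]
So Condition \ref{c3}(iv) holds and Theorem \ref{t2} applies. \qed

\subsection{Proof of Theorem \ref{t1} and Corollary \ref{cor1}: case (b)}
Here $q$ may jump and Condition \ref{c3}(iv) may fail, so we bound $b_n$ in \eqref{key} directly.

\textit{Step} 1. We show that $\sigma_n^2\le C/K_n$, with $C$ independent of $\gamma$. The function $\pi\bar a=E\{a(\cdot)1(R>\cdot)\}$ has bounded variation by Condition \ref{c1}(ii). Hence, after extending $q$ by zero outside $[0,\bar s)$, $q$ is bounded and $\pi q$ has bounded variation. The identity
\[
\pi(s)\{q(s)-q(s')\}=(\pi q)(s)-(\pi q)(s')+q(s')\{\pi(s')-\pi(s)\}
\]
then gives $\int|q(s)-q(s-u)|^2\pi(s)ds\le C|u|$.

Let $j$ be the largest odd integer with $4j\le K_-$. Let $\omega$ be Jackson's kernel, the probability density on $[-\bar s,\bar s]$ proportional to $[\sin\{j\arcsin(u/\bar s)\}/u]^4$. On that interval it is a polynomial of degree less than $K_-$, and $\int|u|\omega(u)du\le C/j$. The convolution $q*\omega$ is therefore a polynomial of degree less than $K_-$ on $[0,\bar s]$. Jensen's inequality gives $\int_0^{\bar s}|q-q*\omega|^2\pi\le C/j$, and \eqref{norm} proves the claim. Steps 1--3 of Appendix A are now available.

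\textit{Step} 2. We expand the log-likelihood. Let $\theta\in\Theta_n$, and suppose that $H(p_{\theta_0,G},p_0)\preceq n^{-1/2}$. Since $p_{\theta_0,G}/p_0\le C$, we have $\|T(f_G-f_0)\|_{P,2}\preceq n^{-1/2}$. Because $v\le\bar v$, the Taylor polynomial $U$ of $f_G-f_0$ of degree $K_+$ satisfies
\begin{equation}\label{tay}
\|f_G-f_0-U\|_\infty\preceq n^{-1/2-\gamma},
\end{equation}
and the same bound holds for the derivative. By Lemma \ref{lr}, $f_G-f_0$ and its derivative are then $\preceq n^{-1/2}$ uniformly. So $\|\dot p_{\theta_0,G}-\dot p_0\|_\infty\preceq n^{-1/2}$. As $\ddot p$ is bounded, for any polynomial $U$ of degree at most $K_+$ that obeys \eqref{tay},
\[
\|p_{\theta,G}/p_0-1-g\|_\infty\preceq n^{-1/2-\gamma},\qquad g=(\theta-\theta_0)^\T\zeta+TU,\qquad\|g\|_\infty\preceq n^{-1/2}.
\]
Both $g$ and $p_{\theta,G}/p_0-1$ have mean zero. Hence $\chi=\log(p_{\theta,G}/p_0)-g$ has $\|\chi\|_\infty\preceq n^{-1/2-\gamma}$ and $E\chi=-\|g\|_{P,2}^2/2+o(n^{-1})$. The functions $g$ lie in a space of dimension $O(K_n)$, so the basic net shows that Lemma \ref{lb} applies to $\chi1_{\W}$. Thus, uniformly,
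\begin{equation}\label{quad}
L_n(\theta,G)=\sum_{i=1}^ng(w_i)-\tfrac12n\|g\|_{P,2}^2+o_P(1).
\end{equation}

\textit{Step} 3. We bound the bias. By \eqref{lip} and \eqref{crude}, Step 2 applies to $G=\hat G_\theta$. Decompose $TU=g_1+g_2$, where $g_1\in\mathcal E_-$ and $g_2$ lies in the orthogonal complement $\mathcal E$ of $\mathcal E_-$ in $\mathcal E_+$. Since $\|g_1\|_{P,2}\preceq n^{-1/2}$, Lemma \ref{lr} realizes $g_1$ by a function $\varphi$ with $\|\varphi\|_\infty\preceq n^{-\gamma}$. So $G'=(1+\varphi)G_0\in\mathcal G$, and \eqref{quad} holds for $G'$ with $g_1$ in place of $TU$.

Subtracting the two expansions and using $L_n(\theta,\hat G_\theta)\ge L_n(\theta,G')-n^{-1}$, we get
\[
\tfrac12n\|g_2\|_{P,2}^2\le\sum_{i=1}^ng_2(w_i)-n^{1/2}h^\T E(\zeta g_2)+o_P(1).
\]
The score $\psi$ is orthogonal to $\mathcal E_+$, since $Tb=\mathcal M(\tilde b)$ for the non-random function $\tilde b$ defined by $\int_0^s\tilde b\lambda_0=\int_0^sb/\bar F_0(s)$. Therefore $|E(\zeta g_2)|=|E\{g_2T(q-U_n)\}|\le\sigma_n\|g_2\|_{P,2}$.

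Let $Y_n$ be the norm of the linear functional $g\mapsto n^{-1/2}\sum_ig(w_i)$ on $\mathcal E$. Expanding in an orthonormal basis gives $E(Y_n^2)=\dim\mathcal E\le2\gamma K_n+1$. The last display implies
\[
n^{1/2}\|g_2\|_{P,2}\le2Y_n+2\sigma_n|h|+o_P(1).
\]
Since $T(q-U_n)$ is orthogonal to $g_1$, \eqref{tay} gives $b_n(\theta)=n^{1/2}E\{g_2T(q-U_n)\}+o(1)$. Hence, uniformly on $\Theta_n$,
\[
|b_n(\theta)|\le2\sigma_nY_n+o_P(1)(1+|h|),\qquad\limsup_nE(\sigma_n^2Y_n^2)\le C\gamma .
\]
Applying \eqref{key} in both directions yields
\[
\sup_{\theta\in\Theta_n}\frac{|L_n(\theta)-L_n(\theta_0)-Q_n(h)|}{(1+|h|)^2}\le2\sigma_nY_n+o_P(1).
\]
The left side does not depend on $\gamma$, because $\psi_n=\psi$ makes the constants in \eqref{lip} and the set $\Theta_n$ independent of $\gamma$. Letting $\gamma\downarrow0$ proves \eqref{final}, and the last paragraph of Appendix A completes the proof. \qed

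\section{Proof of Corollary \ref{cor2}}

By a change of location and scale, assume that $\int v\,dG_0=0$ and $\theta_0=m$. Put $W=\sum_j(y_j-\bar y)^2$. Then $W\sim\theta\chi^2_{m-1}$ is independent of $\bar y$, and $\bar y$ has law $G*N(0,\theta/m)$. In this appendix $\phi$ is the standard normal density, $f_G=G*\phi$ and $f_0=f_{G_0}$.

\textit{Part} (i). We first verify Condition \ref{c2}. With $V=\sum_j(y_j-v)^2$ we have $|\dot p|+|\ddot p|\le C(1+V)^2p$ and $p\le Ce^{-cV}$. On $\W=\{\max_j|y_j|\le C\log n\}$ we have $p_0\ge\exp\{-C(\log n)^2\}$. These bounds give parts (i) and (iii). The mixture densities of $\bar y$ are analytic and uniformly bounded on a strip. Piecewise Taylor approximation, as in Appendix B, gives (iv) with $D_n=C(\log n)^3$.

The law of $W$ gives the first half of (ii). By the heat equation, the derivative in $\theta$ of the density of $\bar y$ at $\theta_0$ is $f_G''/(2m)$. For $F=f_G-f_0$, a second difference with step $\eta$ gives
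\[
\|F''\|_1\le4\eta^{-2}\|F\|_1+C\eta^2\|F^{(4)}\|_1,\qquad\|F^{(4)}\|_1\le C .
\]
The choice $\eta=\|F\|_1^{1/4}$ proves the second half of (ii).

We turn to Condition \ref{c3}. The score is
\[
\zeta=\psi+\frac{f_0''(\bar y)}{2mf_0(\bar y)},\qquad\psi=\frac{W-(m-1)\theta_0}{2\theta_0^2}.
\]
Let $\psi_n$ be $\psi$ truncated at $\log n$ and recentred. It has mean zero for every $v$, and $\|\psi_n-\psi\|_{P,2}\le n^{-c}$. Put $b=(\log n)^{1/8}$ and $K=\lceil(\log n)^{1/2}\rceil$, and let $G_b$ be the restriction of $G_0$ to $[-b,b]$. The conditional Jensen inequality gives
\[
\int(f_0''-f_{G_b}'')^2/f_0\le E[\{(\bar y-v)^2-1\}^21(|v|>b)]\le Ce^{-cb}.
\]
By Lemma \ref{lm}(ii), choose $\varphi$ with $\int v^j\varphi\,dG_0=\int(v^j)''dG_b$ for $0\le j\le K$ and $\|\varphi\|_\infty\le(Cb)^K=n^{o(1)}$. Jensen's inequality and $\int v\,dG_0=0$ give $f_0\ge c\phi$. The Hermite expansion $\phi(s-v)=\phi(s)\sum_jv^j\mathrm{He}_j(s)/j!$ therefore yields
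\[
\int(f_{\varphi G_0}-f_{G_b}'')^2/f_0\le C\sum_{j>K}(Cb)^{2j}/j!\le e^{-K}.
\]
With $\varphi_n=\varphi/(2m)$, the error $\|r_n\|_{P,2}$ is smaller than every power of $1/\log n$. Also $|A\varphi_n|\le\|\varphi_n\|_\infty\preceq1$. So Theorem \ref{t2} applies, with $J=(m-1)/(2\theta_0^2)$ and $J^{-1}Z_n=n^{1/2}(\widetilde\theta-\theta_0)$.

\textit{Part} (ii). Now $v=0$ almost surely. The family of possible laws of $\bar y$ shrinks as $\theta$ increases, and the likelihood contributed by the within-group deviations is strictly decreasing for $\theta>\widetilde\theta$. Hence $\hat\theta\le\widetilde\theta$ whenever $\widetilde\theta$ is interior to $\Theta$, an event whose probability tends to one.

On that event, either $\hat\theta=\min\Theta<\theta_0$ or $\hat\theta$ is interior. In the latter case take a finitely supported maximizer $\hat G$ \cite{Lindsay}, and let $\hat E_i$ be the fitted conditional expectation over $v$ given $w_i$. Stationarity in $\theta$ and under rescaling of $\hat G$ gives
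\[
\sum_{i,j}\hat E_i(y_{ij}-v)^2=nm\hat\theta,\qquad\sum_{i,j}\hat E_i\{(y_{ij}-v)v\}=0 .
\]
It follows that $\hat\theta\le\theta^\dagger=\sum_{i,j}y_{ij}^2/(nm)$. The vector $n^{1/2}(\widetilde\theta-\theta_0,\theta^\dagger-\theta_0)$ has a centred normal limit with correlation $\{(m-1)/m\}^{1/2}<1$. The minimum of its two coordinates is thus negative with limiting probability greater than $1/2$. \qed

\end{document}
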